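\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm,a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbf R}\newcommand\Z{\mathbf Z}\newcommand\T{\mathbf T}
\newcommand\uU{\underline U}\newcommand\eps{\varepsilon}\newcommand\vk{\varkappa}
\newcommand\p{\partial}\newcommand\rr{\mathsf r}\newcommand\cc{\mathsf c}
\newcommand\se{\mathsf e}\newcommand\bw{\mathbf w}\newcommand\tn{\tilde\nu}
\newcommand\cE{\mathcal E}\newcommand\cJ{\mathcal J}\newcommand\cB{\mathcal B}
\DeclareMathOperator\dist{dist}

\title[Periodic waves of Klein--Gordon equations in the plane]{Nonlinear asymptotic stability and modulation behavior near periodic waves of generic Klein--Gordon equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

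\begin{document}

\begin{abstract}
We study the periodic kink trains of $U_{tt}-\Delta U+W'(U)=0$ in two space dimensions, with $W$ real-analytic and periodic. We introduce a non-degeneracy condition on their Floquet spectrum and prove that it holds generically. We then show that it implies nonlinear asymptotic stability under small compactly supported Gevrey perturbations. The phase of the perturbed wave decays at dispersive rates, scatters, and obeys at leading order an averaged equation with constant coefficients. No integrable structure is used. The nonlinearity is quadratic, the linear decay is not integrable in time, and there are always infinitely many space-time resonances, at which we assume neither a cancellation nor a separation property.
\end{abstract}

\maketitle

\section{Introduction}

For periodic waves of parabolic systems, a suitable form of spectral stability is known to imply nonlinear asymptotic stability and slow modulation behavior \cite{Sc,JNRZ}. In \cite{R}, Rodrigues recovered this description for the \emph{linearized} Korteweg--de Vries equation. He set the goal of deducing nonlinear Hamiltonian dynamics from spectral assumptions, and suggested looking at periodic plane waves in high enough dimension. We carry this out for a class of non-integrable equations, already in dimension two.

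\subsection{Preliminary observations}

For the Korteweg--de Vries equation, nonlinear large-time asymptotics near periodic waves follow from inverse scattering \cite{MT}. Bukieda and de Rijk \cite{BdR} proved nonlinear \emph{bounded} modulational stability of cnoidal waves, by a variational method that applies in principle to other Hamiltonian systems. See also \cite{BGdR} for monochromatic waves. That method does not give decay. Asymptotic stability is known for a \emph{single} planar kink of the $\phi^4$ model, in dimension three \cite{C2} and, under odd perturbations, in dimension two \cite{CY}. We have not found in the literature an asymptotic stability theorem, under localized perturbations, for a periodic wave of a non-integrable Hamiltonian equation that cannot be reduced to a constant state.

We consider
\begin{equation}\label{KG}
U_{tt}-U_{xx}-U_{yy}+W'(U)=0,\qquad (x,y)\in\R^2,
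\end{equation}
with $W$ real-analytic and periodic. A \emph{kink train} is a subluminal traveling wave whose profile has a positive periodic derivative. These are the subluminal rotational waves of \cite{JMMP}. After a Lorentz transformation and a dilation it is a steady solution $\uU(x)$, and $a=\uU'>0$ has period one. Conversely, every positive analytic $a$ of period one arises in this way, with $W$ given by $W(\uU)=a^2/2$.

Writing $U=\uU(x+\psi)$ and linearizing gives
\begin{equation}\label{lin}
\psi_{tt}-\psi_{yy}+H\psi=0,\qquad H=-a^{-2}\p_x\,a^2\,\p_x\ge0,
\end{equation}
so kink trains are spectrally stable. We denote by $m_0(\xi)^2\le m_1(\xi)^2\le\cdots$, with $m_j\ge0$, the eigenvalues of $H$ with Floquet exponent $\xi\in\T=\R/2\pi\Z$. The range of $m_j$ is the $j$th \emph{band}. Near zero, $m_0(\xi)\sim c_0|\xi|$, where $c_0=(\int_0^1a^2\int_0^1a^{-2})^{-1/2}$ is the sound speed.

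On the line, the conserved quantity $\int a^2\psi_t$ creates a phase shift that does not decay. Dimension two is thus the lowest in which one can expect $U$ to converge to $\uU$ uniformly.

\subsection{Dispersive spectral stability}

A \emph{triad} is a choice of three functions $\lambda_i=\pm m_{j_i}$. On $\Gamma=\{\xi\in\T^3:\xi_1+\xi_2+\xi_3=0\}$ we set
$$
\Omega=\lambda_1(\xi_1)+\lambda_2(\xi_2)+\lambda_3(\xi_3),\qquad v_i=\lambda_i'(\xi_i).
$$
A \emph{resonance} is a zero of $\Omega$ at which no $\lambda_i$ vanishes. We say that $\uU$ satisfies \emph{condition} (A) if the following hold.
\begin{itemize}
\item[(A1)] All gaps between bands are open, and no positive band edge lies in $\pi\Z$.
\item[(A2)] For every $j\ge1$, $\max|m_j'|\ne c_0$.
\item[(A3)] At every resonance of every triad, $v_1,v_2,v_3$ are not all equal, and $v_p=v_q$ with $p\neq q$ implies $\lambda_p''+\lambda_q''\ne0$.
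\end{itemize}
This condition does not exclude space-time resonances, that is, resonances with two equal velocities. Every kink train with non-constant $a$ has infinitely many of them; see Subsection~\ref{s:res}.

Fix a complex strip around $\R$. Let $\mathcal A$ be the closure of the real trigonometric polynomials of period one for the supremum norm on this strip.

\begin{theorem}{\emph{Genericity.}}\label{th:gen}
Condition \textup{(A)} holds when $\log a$ belongs to a dense $G_\delta$ subset of $\mathcal A$.
\end{theorem}

\subsection{Asymptotic stability}

Since $W'$ is Lipschitz, smooth perturbations of $\uU$ exist globally. If they are initially supported in the disk of radius $R_0$, then for $t\ge0$ on their support
$$
s:=\sqrt{(t+R_0+1)^2-y^2}\ \ge\ \sqrt{1+2t}.
$$
Moreover $s$ is comparable to $1+t$ when $|y|\le\vartheta t$ with $\vartheta<1$.

\begin{theorem}{\emph{Nonlinear asymptotic stability.}}\label{th:main}
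Let $\uU$ satisfy \textup{(A)}, and let $\sigma_2\in(\frac89,1)$, $R_0>0$ and $\delta>0$. There exist $\eps_0>0$ and $C$ with the following property. Let $w_0,w_1$ be real, supported in the disk of radius $R_0$, and such that
$$
\eps:=\big\|e^{\langle D\rangle^{\sigma_2}}(w_0,w_1)\big\|_{L^2(\R^2)}\le\eps_0 .
$$
Then the solution of \eqref{KG} with data $(\uU+w_0,w_1)$ is $U=\uU(x+\psi)$, where for $t\ge0$, on the support of $\psi$,
$$
|\psi|\le C\eps\,s^{-\frac23+\delta},\qquad
|\psi_x|+\frac{s}{1+t}\big(|\psi_t|+|\psi_y|\big)\le C\eps\,s^{-\frac56+\delta}.
$$
In particular $\|U(t)-\uU\|_{L^\infty(\R^2)}\le C\eps(1+t)^{-\frac13+\delta}$.
\end{theorem}

The exponents $\frac23$ and $\frac56$ are those that stationary phase predicts for \eqref{lin}, at the sound front and at the inflection points of the bands respectively.

\subsection{Slow modulation behavior}

As in \cite{R}, the averaged dynamics is the linearized Whitham equation, here $\psi_{tt}=c_0^2\psi_{xx}+\psi_{yy}$, corrected by the dispersion of the critical spectral curve:
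\begin{equation}\label{av}
\psi_{tt}-\psi_{yy}+m_0(D_x)^2\psi=0 .
\end{equation}

\begin{theorem}{\emph{Scattering and averaged dynamics.}}\label{th:scat}
In the setting of Theorem~\ref{th:main} there exist, on a region $\{s\ge T_0\}$, a solution $\psi_\infty$ of \eqref{lin} and a solution $\psi_{\rm av}$ of \eqref{av}, with $x$-frequencies in $[-1,1]$, such that
$$
|\psi-\psi_\infty|\le C\eps^2s^{-1+\delta},\qquad |\psi-\psi_{\rm av}|\le C\eps\,s^{-\frac56+\delta}.
$$
\end{theorem}

\subsection{Perspectives}

We do not expect the rates to be optimal near the light cone $|y|=t$. We do not know whether Gevrey regularity can be replaced by Sobolev regularity. Waves that violate (A) are not treated. They include those of the sine-Gordon equation, which have only one open gap. Non-integrable equations on the line remain out of reach of our method.

\subsection{Structure of the paper}

In hyperbolic coordinates for $(t,y)$, which go back to \cite{Kl}, the problem becomes essentially one-dimensional, with a quadratic term carrying a factor $s^{-1/2}$. We measure in $L^2$ the wave emitted during each interval $T\le s\le2T$, and show that its size is almost $T^{-1/2}$. By finite speed of propagation this also bounds its Bloch transform pointwise. At a space-time resonance the estimate is exactly critical. However, the worst contribution is \emph{quadratic} in the waves emitted at time $\sqrt T$, and this absorbs any power of $\log T$. Gevrey regularity turns polynomial losses in frequency into such powers.

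The notion of space-time resonance comes from \cite{GMS}. Such resonances were treated for constant-coefficient systems in \cite{Ge,BG,DIP}. Our bilinear estimates use Bourgain's spaces \cite{Bo}, and the decreasing Gevrey radius is borrowed from \cite{MV,BM}. The use of the convexity of the quasimomentum for dispersion is due to Korotyaev \cite{Kor} and Cuccagna \cite{C1}.

Section~\ref{s:spec} describes the spectrum and its resonances and states the bilinear estimates. Sections~\ref{s:stab} and~\ref{s:beh} prove Theorems~\ref{th:main} and~\ref{th:scat}. Theorem~\ref{th:gen} is proved in Appendix~\ref{s:gen}, and the bilinear estimates in Appendix~\ref{s:bil}. Except in Appendix~\ref{s:gen}, we assume (A).

\section{Spectral preparation}\label{s:spec}

\subsection{Integral transform}

Let $h_{j,\xi}$ satisfy $Hh=m_j(\xi)^2h$, $h(\theta+1)=e^{i\xi}h(\theta)$ and $\int_0^1|h|^2a^2=1$. Set $g_{j,\xi}=h_{j,\xi}'/m_j(\xi)$. We use the Bloch--Fourier transform
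$$
\hat f(j,\xi,\nu)=\frac1{4\pi^2}\iint f(\theta,\eta)\,\overline{h_{j,\xi}(\theta)}\,e^{-i\nu\eta}a^2\,d\theta\, d\eta,\qquad
f=\sum_{j\ge0}\iint \hat f\,h_{j,\xi}\,e^{i\nu\eta}\,d\xi\, d\nu .
$$
We write $\check f$ when $h$ is replaced by $g$, and $\se_{j,\xi}$ for either $h_{j,\xi}$ or $g_{j,\xi}$. One has
\begin{equation}\label{loc}
\se_{j,\xi}(\theta)=\sum_{\zeta\in\xi+2\pi\Z}c_\zeta e^{i\zeta\theta},\qquad |c_\zeta|\lesssim e^{-c\,||\zeta|-\pi j|}.
\end{equation}
Indeed $ah$ and $ag$ are normalized eigenfunctions of $-\p^2+V$, with the analytic potentials $V=a''/a$ and $V=a(1/a)''$. Their coefficients solve $(\zeta^2-m^2)c=-\widehat V*c$, where $m=m_j(\xi)=\pi j+O(1)$. Multiply by the weight $\exp(c\min(||\zeta|-m|,M))$. Where $||\zeta|-m|$ exceeds a large constant, the convolution is absorbed in $\ell^2$, uniformly in $M$. Dividing by $a$ gives \eqref{loc}. Consequently
\begin{equation}\label{coef}
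\Big|\int_0^1\se_{j_1,\xi_1}\se_{j_2,\xi_2}\overline{\se_{j,\xi_1+\xi_2}}\,a^2\Big|\lesssim e^{-c\ell},\qquad \ell=(|j-j_2|-j_1)_+ .
\end{equation}

\subsection{Spectrum of $H$}

We reflect bands and gaps to $m<0$ and recall three classical facts on Hill operators whose spectrum starts at zero \cite{MO,Kor,Tr}.
\begin{itemize}
\item[(S1)] The half-trace $\Delta(m)$ of the monodromy matrix of $H-m^2$ is bounded on $\R$ with all its derivatives, and has a critical point in each gap. On the bands $\Delta=\cos k$, where the quasimomentum $k$ is odd, increasing, maps the $j$th band onto $[j\pi,(j+1)\pi]$, and satisfies $m_j(\pm k(m))=m$ there.
\item[(S2)] As $m\to\infty$ in the closed bands, $k(m)=m-(\bar V+o(1))/(2m)$, where $\bar V=\int_0^1(a'/a)^2>0$. Since $a$ is analytic, the $n$th gap has length $O(e^{-cn})$.
\item[(S3)] Inside the bands $k(m)=m+\int_\R\rho(t)(t-m)^{-1}dt$, where $\rho\ge0$ is supported on the gaps and $\cosh(\pi\rho)=|\Delta|$ there.
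\end{itemize}
It follows that
\begin{equation}\label{k1}
|m_j'|=1/k',\qquad m_j''=-k''/k'^3,\qquad k'\ge1+c\langle m\rangle^{-2},\qquad k'''\ge c\langle m\rangle^{-4}.
\end{equation}
In particular $c_0<1$. Let $\gamma$ be the gap nearest to $m$, and let $d=\dist(k(m),\pi\Z)$, which is also $\dist(\xi,\pi\Z)$. Differentiating $\Delta=\cos k$, and expanding $\Delta$ at its critical point in $\gamma$, gives
\begin{equation}\label{k2}
k'\lesssim d^{-1},\qquad |k''|\lesssim d^{-3},\qquad d\lesssim\dist(m,\gamma)+|\gamma| .
\end{equation}
With $G(m)=\int_\gamma\rho(t)(t-m)^{-2}dt$ we have
\begin{equation}\label{k3}
k'=1+G+O(\langle m\rangle^{-2}),\quad k''=G'+O(1),\quad G\lesssim\frac{|\gamma|}{\dist(m,\gamma)^2},\quad |G'|\ge\frac{G}{\dist(m,\gamma)+|\gamma|}.
\end{equation}

\begin{lemma}\label{l:band}
\textup{(i)} On $(0,\pi)$, $|m_j''(\xi)|\gtrsim(1+j)^{-4}|\xi-\xi_j^*|$ for some $\xi_j^*$. Moreover $\xi_0^*=0$ and $m_0''<0$.

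\textup{(ii)} Phases can be chosen on each half of $\T$ so that $|\p_\xi(e^{-i\xi\theta}\se_{j,\xi})|\lesssim(1+j)^C/d$.

\textup{(iii)} There are $c_1,c_2>0$, with $6c_1<c_0$, such that for $j\ge1$ and $\lambda=\pm m_j$ the set $\{|\lambda'-c_0|\le3c_1\}$ consists of at most two intervals. They are at distance at least $c_2$ from each other, and $|\lambda''|\ge c_2$ on them.
\end{lemma}

\begin{proof}
(i) By (S3), $\rho(t)\lesssim|t-m|^{1/2}$. Splitting the integral at $|t-m|=r$ gives $G\le Cr^{-1/2}+r|G'|$, hence $G^3\lesssim|G'|$. By \eqref{k3}, $|m_j''|\gtrsim1$ wherever $k'$ exceeds a large constant. Since $k'$ is convex, the rest of the band is an interval containing the zero of $k''$, and there the claim follows from \eqref{k1}.

(ii) By \eqref{k2}, $|m_j(\xi)-m_{j\pm1}(\xi)|\gtrsim d$. The claim is then first-order perturbation theory. For $j=0$ and $\xi$ near $0$, one uses that $h_{0,\xi}$ is smooth in $\xi$ and that $h_{0,0}$ is constant.

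(iii) On each half of $\T$, $|\lambda'|$ increases from $0$ to its maximum and returns to $0$. For bounded $j$ the claim follows from (A2) and (i). For large $j$, the bound $|\lambda'|\le c_0+3c_1<1$ forces $G\gtrsim1$. By \eqref{k3} and \eqref{k2}, $d$ is then exponentially small and $|k''|$ exponentially large. So there is one interval next to each band edge, and $|\lambda''|$ is large on it.
\end{proof}

\subsection{Resonances}\label{s:res}

By (S2), for large odd $n$ the equation $2k(m)+k(2m)=2\pi n$ has a solution with $2m-\pi n\sim5\bar V/(4\pi n)$. It gives a resonance $m+m=2m$ with $v_1=v_2$. These are the space-time resonances mentioned in the introduction.

Fix a triad and set $N=2+\max j_i$ and $\rr=\prod_i\min(1,|\lambda_i|)$. An \emph{$i$-slice} of a subset of $\Gamma$ is obtained by fixing $\xi_i$. If $(i,p,q)$ is a cyclic permutation of $(1,2,3)$, the first two derivatives of $\Omega$ along an $i$-slice are $D_i\Omega=v_p-v_q$ and $\lambda_p''+\lambda_q''$.

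\begin{proposition}\label{p:geo}
There is $\vk=cN^{-C}$ such that $\mathcal R=\{\rr>0,\ |\Omega|\le\vk\rr\}$ is covered by at most $\vk^{-1}$ convex polygons, called cells. Each cell has an index $i_0$ such that, on the cell:
\begin{itemize}
\item[(a)] $|D_{i_0}\Omega|\ge\vk\rr$;
\item[(b)] on each $i$-slice $\Omega$ has at most two monotonicity intervals and, if $i\ne i_0$, every set $\{|\Omega-E|\le L\}$ has length at most $L^{1/2}/\vk$;
\item[(c)] $\int\rr\,\mathbf 1_{|\Omega|\le L}\mathbf 1_{|D_i\Omega|\le u}\,d\xi\le Lu/\vk$ for all $i$, $L$ and $u$.
\end{itemize}
\end{proposition}

\begin{proof}
Decreasing $\vk$ weakens the statement, so powers of $\vk$ are immaterial. Call an index $i$ \emph{regular} at a point if either $|D_i\Omega|\ge\vk$, or
\begin{equation}\label{fold}
|v_p|,|v_q|\ge\vk,\qquad \min(|\lambda_p''|,|\lambda_q''|)\le\vk^{-1},\qquad|\lambda_p''+\lambda_q''|\ge\vk .
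\end{equation}
We first show that at each point of $\mathcal R$ there is $i_0$ such that the other two indices are regular, and such that either $|D_{i_0}\Omega|\ge\vk$ or the point is \emph{sonic} in the sense of Step~1. Write $\mu_i=|\lambda_i(\xi_i)|$, ordered so that $\mu_1\le\mu_2\le\mu_3$. Let $r_0$ be a small constant.

\emph{Step 1: $\mu_1\le r_0$.} Then $j_1=0$ and $\rr\le\mu_1\le c_0|\xi_1|\lesssim r_0$.

Suppose $j_2=j_3=0$. By Lemma~\ref{l:band}(i), $m_0-c|\sin(\xi/2)|$ is concave on $[0,2\pi]$ for small $c$, hence subadditive on $\T$. The angles of a triangle satisfy
$$
\sin A+\sin B-\sin C=4\sin\tfrac A2\sin\tfrac B2\cos\tfrac C2\ge\tfrac12\sin A\sin B\sin C .
$$
So $|\Omega|\gtrsim\rr$ and the point is not in $\mathcal R$.

Otherwise, at a point of $\mathcal R$, $\lambda_2$ and $\lambda_3$ have opposite signs and $\mu_3-\mu_2\le2r_0$. Suppose $j_2\ne j_3$. Then $\mu_2$ and $\mu_3$ lie on either side of a gap, whose index tends to infinity as $r_0\to0$ by (A1). We have
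$$
|\xi_1|\le k(\mu_3)-k(\mu_2)=(\mu_3-\mu_2)\Big(1+\int\frac{\rho(t)\,dt}{(t-\mu_2)(t-\mu_3)}\Big).
$$
That gap contributes negatively to the integral, and the others contribute $O(\mu_2^{-2})$. Since $c_0<1$, we get $|\Omega|\gtrsim|\xi_1|$, so this case does not occur either.

Thus $\lambda_3=-\lambda_2$ and $j_2\ge1$. By reflection we may assume $\lambda_1=c_0\xi_1+O(\xi_1^3)$. Then
$$
\Omega=\lambda_1(\xi_1)-\int_{\xi_2}^{\xi_2+\xi_1}\lambda_2',\qquad v_3=\lambda_2'(\xi_2+\xi_1),
$$
so $|\lambda_2'-c_0|\le c_1$ somewhere between $\xi_2$ and $\xi_2+\xi_1$. This segment meets only one of the intervals of Lemma~\ref{l:band}(iii). Hence either $|v_2-v_3|\ge c_1$, or $v_2$ and $v_3$ are both within $2c_1$ of $c_0$. In the second case we call the point sonic. For $q=2,3$, either $|v_1-v_q|\ge c_1$, or $|v_q-c_0|\le2c_1$ and $|\lambda_q''|\ge c_2\ge2|\lambda_1''|$. So the claim holds with $i_0=1$.

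\emph{Step 2: $\mu_1\ge r_0$.} For bounded $N$ the claim follows from (A3) by compactness. Note that if two velocities vanish then all $\xi_i$ lie in $\pi\Z$, so all three vanish.

Let $N$ be large and $|\Omega|\le N^{-2}$. Then $\lambda_1,\lambda_2,-\lambda_3$ have the same sign, and $\mu_2,\mu_3$ are comparable to $N$. Call $i$ \emph{near} if $\dist(\xi_i,\pi\Z)\le N^{-2}$.

At most one index is near. Otherwise all $\xi_i$ are within $2N^{-2}$ of $\pi\Z$, and there are positive band edges $b_i$ with $|b_1+b_2-b_3|\le5N^{-2}$. By (S2), $b_2-b_3\in\pi\Z+[-o(1/N),C/N]$. If $b_1$ is bounded, this contradicts (A1). If $b_1$ is large, then $b_1\in\pi\Z+[\bar V/(4b_1),\bar V/b_1]$ with $b_1\lesssim N$, again a contradiction.

Let $K(m)=1+\int_{|t|\le\sqrt N}\rho(t)(t-m)^{-2}dt$. For $m\ge2\sqrt N$, $K-1$ is comparable to $m^{-2}$, $-K'$ is comparable to $m^{-3}$, and
$$
k'=K+G+O(N^{-\infty}),\qquad k''=K'+G'+O(N^{-\infty}).
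$$
For $m\le2\sqrt N$, \eqref{k1} gives $k'\ge1+c/N$. Call $i$ \emph{steep} if $\mu_i\ge2\sqrt N$ and $G(\mu_i)\ge N^{-16}$. By \eqref{k2} and \eqref{k3}, a steep index is near and has $|k''(\mu_i)|\ge N^{100}$.

Suppose $|v_p-v_q|\le N^{-20}$. One of $p,q$ is not near, and for it $|\lambda''|\lesssim N^6$ by \eqref{k2}. By \eqref{k2} again, both velocities are $\gtrsim N^{-2}$ in modulus, and so $|k'(\mu_p)-k'(\mu_q)|\lesssim N^{-16}$. If $p$ or $q$ is steep, \eqref{fold} follows.

Since $\mu_3-\mu_2\ge r_0/2$, both $k'(\mu_1)$ and $k'(\mu_2)$ exceed $K(\mu_3)+cN^{-3}$. So if $3\in\{p,q\}$, then $3$ is steep.

There remains the case $\{p,q\}=\{1,2\}$ with neither index steep. Then $\mu_1\ge2\sqrt N$ and $|K(\mu_1)-K(\mu_2)|\lesssim N^{-16}$, so $|\mu_1-\mu_2|\lesssim N^{-13}$. One of $\mu_1,\mu_2$, hence each of them, is at distance $\gtrsim N^{-2}$ from the gaps. Therefore $k''(\mu_1),k''(\mu_2)\le-cN^{-3}$, and \eqref{fold} holds because $\lambda_1$ and $\lambda_2$ have the same sign. So all indices are regular.

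Finally suppose that all three velocities are within $N^{-20}$ of each other. Then $3$ is steep, so $1$ and $2$ are not, and $\mu_1,\mu_2=\mu_3/2+o(1)$. The velocities have the same sign, so $\xi\in\Gamma$ means $k(\mu_1)+k(\mu_2)-k(\mu_3)\in2\pi\Z$. By (S2) this number is $-(\frac32\bar V+o(1))/\mu_3$, which is impossible. This proves the claim.

\emph{Step 3: cells.} On each half of $\T$, $k''$ is monotone and $\lambda_i'$ has at most two monotonicity intervals. We cut each half into $O(\vk^{-20})$ intervals $J_i$ on which $\lambda_i'$ is monotone and on which $\xi$, $\lambda_i'$ and $\arctan k''$ vary by at most $\vk^{20}$. The cells are the sets $\Gamma\cap(J_1\times J_2\times J_3)$ that meet $\mathcal R$. In each we pick a point of $\mathcal R$ and its index $i_0$.

A bound $|D_i\Omega|\ge\vk$ extends to the cell up to a factor $2$. Likewise \eqref{fold} extends to $J_p\times J_q$. Indeed, on each of these two intervals either $|k''|\le\vk^{-6}$ somewhere, and then $\lambda''$ varies by $O(\vk^8)$, or $|\lambda''|\gtrsim\vk^{-3}$ throughout. Set $\rr'=|\xi_{i_0}|$ if the chosen point is sonic and $\rr'=1$ otherwise. In the sonic case the points $\xi_2$ and $\xi_2+\xi_1$ of Step~1 stay in one interval of Lemma~\ref{l:band}(iii). So in both cases $|D_{i_0}\Omega|\gtrsim\vk\rr'\ge\vk\rr$ on the cell. This proves (a) and (b).

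For (c), consider first the part of the cell where $\rr'\le Cu\vk^{-3}$. There $\xi_{i_0}$ ranges over a set of length $O(u\vk^{-3})$, and each $i_0$-slice contributes $O(L/\vk)$ by (a).

The other part contributes only if $i\ne i_0$ and \eqref{fold} holds, say with $|\lambda_p''|\lesssim\vk^{-1}$. It has the same form as a cell, with a shorter $J_{i_0}$. Each level set of $D_i\Omega$ in it is a connected arc parametrized by $\xi_i$, because $v_p$ and $v_q$ are monotone and $\lambda_p''+\lambda_q''\ne0$. Along the arc
$$
\frac{d\Omega}{d\xi_i}=v_i-v_p+\frac{(v_p-v_q)\lambda_p''}{\lambda_p''+\lambda_q''}=\pm D_{i_0}\Omega+O(u\vk^{-2}),
$$
which has modulus $\gtrsim\vk\rr$. So $\int\rr\,\mathbf 1_{|\Omega|\le L}\,d\xi_i\lesssim L/\vk$ on each arc. The Jacobian of $(\xi_i,D_i\Omega)$ is $\gtrsim\vk$, and (c) follows.
\end{proof}

\subsection{Bilinear estimates}

For $f(\tau,\xi)$ on $\R\times\T$, let $\tilde f(\zeta,\xi)$ be its Fourier transform in $\tau$. With $L$ dyadic, set
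$$
\|f\|_{B^\pm}=\sum_{L\ge1}L^{\pm1/2}\|\mathbf 1_{L\le\langle\zeta\rangle<2L}\tilde f\|_{L^2},\qquad \|f\|_S=\sup\langle\zeta\rangle^2|\tilde f| .
$$
These Besov spaces have the following standard properties. First, $S\subset B^+\subset L^\infty L^2\cap L^2L^2$ and $L^2L^2\subset B^-$. Second, $f\mapsto\int_1^\tau f$ maps $B^-$ to $B^+$ locally in $\tau$. Third, by interpolation, a function $b(\tau,\xi)$ with $|b|\le1$ and $|\p_\tau b|\le M$ acts on $B^\pm$ by multiplication with norm $\lesssim(1+M)^{1/2}$.

For a triad, a measurable function $\cc$ on $\Gamma$ and $T$ large, define
$$
\cB(f_1,f_2)(\tau,-\xi_3)=T^{1/2}\int_\T\cc(\xi)\,e^{iT\tau\Omega}f_1(\tau,\xi_1)f_2(\tau,\xi_2)\,d\xi_1 .
$$

\begin{proposition}\label{p:bil}
\textup{(i)} If $|\cc|^2\le\prod_i\min(1,|\lambda_i|+1/T)$, then
$$
\|\cB(f_1,f_2)\|_{B^-}\lesssim(N\log T)^C\prod_{i=1,2}\min\big(\|f_i\|_{B^+},T^{-1/4}\|f_i\|_S\big).
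$$
\textup{(ii)} Fix $\epsilon>0$. If $|\cc|\le1$, $j_1\le T^{\epsilon/2}$ and $j_2,j_3\ge T^\epsilon/2$, then
$$
\|\cB(f_1,f_2)\|_{B^-}\lesssim((2+j_1)\log T)^C\min\big(\|f_1\|_{B^+},T^{-1/2}\|f_1\|_S\big)\,\|f_2\|_{B^+}.
$$
\end{proposition}

\section{Stability estimates}\label{s:stab}

\subsection{Reduction to phase dynamics}

Set $t+R_0+1=s\cosh\eta$ and $y=s\sinh\eta$. The perturbation $w=U-\uU$ is supported in $|x|\le s$, $|\eta|\le\log s$. As long as $U_x>0$, define $\varphi(s,\theta,\eta)$ by $U(\theta+\varphi)=\uU(\theta)$, and let $J=1+\varphi_\theta$. Up to null Lagrangians, the action of \eqref{KG} becomes $\frac12\int a^2(\varphi_t^2-\varphi_y^2-\varphi_\theta^2)/J$. In terms of
$$
Z=(Z_0,Z_1,Z_2)=(\varphi_s/J,\ \varphi_\eta/s,\ \varphi_\theta),
$$
its Euler--Lagrange equation is
\begin{equation}\label{sys}
\varphi_s=Z_0+F_0,\qquad
\p_sZ_0+\frac{Z_0}s-\frac{\varphi_{\eta\eta}}{s^2}+H\varphi=\frac{\p_\eta F_1}s+\frac{\p_\theta(a^2F_2)}{a^2},
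\end{equation}
where
$$
F_0=Z_0Z_2,\qquad F_1=-\frac{Z_1Z_2}J,\qquad F_2=\frac{Z_0^2}2-\frac{Z_2^2}J-\frac{Z_1^2+Z_2^2}{2J^2}.
$$

Let $m=m_j(\xi)$, $\tn=(\nu^2+\frac14)^{1/2}$ and $\omega=(m^2+\tn^2/s^2)^{1/2}$. We introduce
$$
X=s^{1/2}\hat\varphi,\qquad Y=s^{1/2}\hat Z_0+\frac X{2s},\qquad f_\pm=e^{\mp ims}\big(\omega^{1/2}X\mp i\omega^{-1/2}Y\big).
$$
Then \eqref{sys} becomes $\p_sf=\mathcal Mf+\mathcal F$, with
$$
\mathcal M=\begin{pmatrix}i(\omega-m)&\frac{\omega_s}{2\omega}e^{-2ims}\\[2pt] \frac{\omega_s}{2\omega}e^{2ims}&-i(\omega-m)\end{pmatrix},\qquad
\mathcal F_\pm=e^{\mp ims}(s\omega)^{1/2}\Big[\hat F_0\mp\frac i\omega\Big(\frac{i\nu}s\hat F_1-m\check F_2+\frac{\hat F_0}{2s}\Big)\Big].
$$
For $s$ comparable to $T$, we call \emph{harmless} any polynomial in $m/\omega$, $\nu/(s\omega)$, $1/(s\omega)$, $(s/T)^{\pm1/2}$ and $(\omega(s)/\omega(T))^{1/2}$. Such a symbol is bounded together with its $s\p_s$ and $m\p_m$ derivatives. The function $\varphi$ (with exponent $-\frac12$) and each $Z_l$ (with exponent $+\frac12$) have the form
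\begin{equation}\label{rep}
s^{-1/2}\sum_{j}\sum_{\iota=\pm}\iint\omega^{\pm1/2}\,\mathsf s_\iota\,e^{i\iota ms}f_\iota\,\se_{j,\xi}(\theta)\,e^{i\nu\eta}\,d\xi\, d\nu,\qquad\mathsf s_\iota\text{ harmless}.
\end{equation}

\begin{lemma}\label{l:lin}
The propagator $\Sigma(s,s')$ of $\mathcal M$ is uniformly bounded when $s$ and $s'$ are comparable. In general
\begin{gather*}
|\Sigma|\lesssim\tn^C(1+|\log(s/s')|),\qquad
|s\p_s\Sigma|\lesssim\frac{\tn^2}{s\omega}|\Sigma|\lesssim\tn|\Sigma|,\\
|(s\p_s)^2\Sigma|+|m\p_m\Sigma|\lesssim\tn^2|\Sigma| ,
\end{gather*}
and the same bounds hold for derivatives in $s'$.
\end{lemma}

\begin{proof}
The diagonal of $\mathcal M$ is imaginary, so $|\Sigma|^2\le\max\omega/\min\omega$ on the time interval. This proves the first claim, and gives $|\Sigma|\lesssim\tn^{1/2}$ in the region $ms\ge1$.

In the region $ms\le1$, $|f|$ is comparable to $|\hat\varphi|+|s\p_s\hat\varphi|$ up to powers of $\tn$, and $(s\p_s)^2\hat\varphi+\nu^2\hat\varphi=-m^2s^2\hat\varphi$. The forward Duhamel kernel is at most $\log(s/s')\le|\log(ms')|$, and $\int_{ms\le1}|\log(ms)|\,m^2s\,ds\lesssim1$. Gronwall's lemma gives the forward bound. The backward one follows from $\det\Sigma=1$.

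Finally $|s\mathcal M|+|s\p_s(s\mathcal M)|\lesssim\tn^2/(s\omega)$, and $\Sigma$ depends only on $(ms,ms',\nu)$.
\end{proof}

\subsection{Norms and bootstrap assumptions}

Let $P_n$, $n\ge0$, be a smooth partition of unity localizing to $|D_\theta|=\pi n+O(1)$. We write $\Lambda$ for $1+n+|\nu|$ or $1+j+|\nu|$. For $\varsigma\in(0,1)$, $0<\kappa\le2$ and $p\in\{2,\infty\}$, let
$$
\|u\|_{\varsigma,\kappa,p}=\sum_n\int e^{\kappa\Lambda^\varsigma}\|P_nu_\nu\|_{L^p(\R)}\,d\nu,
$$
where $u_\nu$ is the Fourier transform of $u$ in $\eta$. We need three properties of these norms.

(N1) One has $\|u\|_{\varsigma,\kappa,\infty}\lesssim\|u\|_{\varsigma,\kappa,2}$. By \eqref{loc}, $\|u\|_{\varsigma,\kappa,2}$ controls $\sum_j\int e^{\kappa\Lambda^\varsigma}\|(\hat u,\check u)\|_{L^2_\xi}\,d\nu$. It is controlled by the same expression for the coefficients of any expansion of $u$ on the $\se_{j,\xi}$.

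(N2) Let $F(x,u)=O(|u|^q)$ be analytic, and periodic in $x$. If $\|u\|_{\varsigma,\varsigma\kappa,\infty}$ is small, then for $b\in\{0,\frac12\}$
$$
\|\Lambda^bF(x,u)\|_{\varsigma,\kappa,2}\lesssim\|u\|_{\varsigma,\varsigma\kappa,\infty}^{q-1}\|\Lambda^bu\|_{\varsigma,\kappa,2}.
$$
To see this, expand in power series, put the factor with the largest $\Lambda$ in $L^2$, and use
\begin{equation}\label{conc}
\Big(\Lambda+\sum\Lambda_i\Big)^\varsigma\le\Lambda^\varsigma+\varsigma\sum\Lambda_i^\varsigma\qquad\text{when all }\Lambda_i\le\Lambda .
\end{equation}

(N3) Let $\bw=(w,w_x,w_s,w_\eta/s)$, as a function of $(x,\eta)$. If $\kappa^{-1/\varsigma}\|(\varphi,Z)\|_{\varsigma,\kappa,\infty}$ is small, then
$$
\|\bw\|_{\varsigma,c\kappa,\infty}+s^{-1/2}\|\bw\|_{\varsigma,c\kappa,2}\lesssim\kappa^{-2/\varsigma}(\log s)\,\|(\varphi,Z)\|_{\varsigma,\kappa,\infty},
$$
and the same holds with $\bw$ and $(\varphi,Z)$ exchanged. Indeed, the norm on the right bounds derivatives of order $n$ with the factor $(C\kappa^{-1/\varsigma})^nn!^{1/\varsigma}$. After a dilation by $\kappa^{-1/\varsigma}$, the map $\theta\mapsto\theta+\varphi$ is close to the identity in a fixed Gevrey class. Such classes are stable under composition and inversion, with uniform bounds \cite{Kom}. Up to this change of variable, $\bw$ and $(\varphi,Z)$ are analytic functions of each other, with periodic coefficients, vanishing together. One returns to the norms above using the size of the support.

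We fix
$$
\tfrac89<\sigma<\sigma_1<\sigma_2,\qquad \tfrac1{3\sigma}<\alpha_1<\alpha<\tfrac38,\qquad\beta=\tfrac12-\delta,
$$
where $\delta<\frac1{100}$ is so small that $\sigma\alpha_1>\frac13+3\delta$ and $\alpha<\frac38-3\delta$. It suffices to prove the theorems with $2\delta$ in place of $\delta$. We shall choose an exponent $A$, then $T_0$ large, then $\eps$ small. Implicit constants do not depend on $T_0$ or $\eps$. \emph{Exponents of logarithms denoted by $C$ do not depend on $A$ either.}

Let $T$ and $R$ range over $2^{\Z}T_0$. For $T\ge T_0$ and $s\in[T,2T]$ set
$$
z^T(s)=\int_T^s\Sigma(T,s')\mathcal F(s')\,ds'.
$$
For all $s>0$ set $f^T(s)=\Sigma(s,T)z^T(2T)$ and $f^{T_0/2}(s)=\Sigma(s,T_0)f(T_0)$. Then on $[T,2T]$
\begin{equation}\label{dec}
f=\sum_{R\le T/2}f^R+\Sigma(s,T)z^T .
\end{equation}
We call the $f^R$ \emph{old} pieces and the last term the \emph{current} piece. Let
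$$
\kappa_T=1+\frac1{\log T},\qquad\cE_T=\eps\,T^{-\beta}(\log T)^{-A}.
$$
The first bootstrap assumption, on an interval $[T_0,s_*]$, is that for all $T_0\le T\le s_*$
\begin{equation}\label{H1}
\|z^T\|_T:=\sum_j\int e^{\kappa_T\Lambda^\sigma}\|z^T(T\tau,j,\xi,\nu)\|_{B^+}\,d\nu\le\cE_T .
\end{equation}
Here $B^+$ is the restriction norm on $1\le\tau\le\min(2,s_*/T)$.

The second assumption concerns the original unknown. Let $\phi=w/a$, $Q=\phi_s+w_xw_s/a^2$, and $\kappa_1(s)=c_3s^{-\alpha_1(\sigma_1-\sigma)}$ with $c_3$ a small constant. We assume that on $[T_0,s_*]$
\begin{equation}\label{H2}
E(s):=\sum_j\int e^{\kappa_1(s)\Lambda^{\sigma_1}}E_{j,\nu}\,d\nu\le\eps s^2,\qquad E_{j,\nu}=\big\|(\hat\phi_s,\omega\hat\phi,\hat\phi,\omega^{-1}\hat Q)\big\|_{L^2_\xi}.
\end{equation}

On the support of $w$, the region $s\le T_0$ is compact. By the standard finite-time theory of semilinear wave equations in Gevrey classes, $w$ is $O_{T_0}(\eps)$ there in the class of order $1/\sigma_2$. After multiplying $\eps$ by a constant depending on $T_0$, we may therefore assume that $E(T_0)\le\eps$ and, given \eqref{H1}, that all old pieces satisfy
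\begin{equation}\label{old0}
\sum_j\int e^{\kappa_R\Lambda^\sigma}\|f^R(2R)\|_{L^2_\xi}\,d\nu\lesssim\cE_R .
\end{equation}
The equation for $w$ is semilinear and, by (N2), locally well posed in the norm $E$. So $E$ is continuous and stays finite slightly beyond $s_*$. Since $\sigma_1>\sigma$, $z^T$ is $C^1$ in time with the weight of \eqref{H1}. Hence $\|z^T\|_T$ is continuous in $s_*$ and tends to $0$ as $s_*\downarrow T$. It thus suffices to improve \eqref{H1} and \eqref{H2} by a factor $2$.

\subsection{Dispersive decay}

For $R\le T/2$ we have $\kappa_R-\kappa_T\gtrsim(\log T)^{-2}$. So for each fixed $n$
\begin{equation}\label{surplus}
\Lambda^ne^{\kappa_T\Lambda^\sigma}\lesssim(\log T)^Ce^{\kappa_R\Lambda^\sigma}.
\end{equation}
Let $\cJ$ range over the bands $j\ge1$ and over the following parts of band $0$: the set $\{m\le1/R\}$ and the dyadic sets $\{r\le m\le2r\}$ with $r\ge1/R$.

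\begin{lemma}\label{l:old}
Let $R\le T/2$. On each $\cJ$ and for each $\nu$, $e^{\pm2imR}f^R_\pm(2R)$ is a sum of two terms $\mathsf b\,\hat u$. Here $\hat u$ is the Bloch transform of a function $u=u_{\cJ,\nu}\in L^1(\R)$, $|\mathsf b|+|m\p_m\mathsf b|\lesssim\Lambda^C$, and for each $n$
$$
\sum_\cJ\int\Lambda^ne^{\kappa_T\Lambda^\sigma}\|u_{\cJ,\nu}\|_{L^1}\,d\nu\lesssim(\log T)^CR^{1/2}\cE_R .
$$
\end{lemma}

\begin{proof}
For each $\nu$, the linear part of \eqref{sys} propagates at speed at most one in $\theta$. So the components $X,Y$ of $f^R(2R)$ are Bloch transforms of functions $\mathsf X,\mathsf Y$ supported in $|\theta|\le4R$.

Choose an even $\chi\ge0$ with compactly supported Fourier transform, such that $\chi\ge1$ on a large fixed interval and $\chi(m)\lesssim e^{-|m|^{\sigma_1}}$. For the three types of $\cJ$, in the order above, let $(\chi_\cJ(m),\omega_\cJ)$ be
$$
\big(m^2[\chi(m-\pi j)+\chi(m+\pi j)],\,1\big),\qquad\big(\chi(Rm),\,1/R\big),\qquad\big((m/r)^2\chi(m/r),\,r\big).
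$$
We take $u=\omega_\cJ^{1/2}\chi_\cJ(\sqrt H)\mathsf X$ and $u=\omega_\cJ^{-1/2}\chi_\cJ(\sqrt H)\mathsf Y$. Up to unimodular constants, $\mathsf b=(\omega/\omega_\cJ)^{\pm1/2}/\chi_\cJ$, with $\omega$ evaluated at time $2R$.

The operator $\chi_\cJ(\sqrt H)$ is a superposition of the $\cos(t\sqrt H)$ with $|t|\lesssim R$. So $u$ is supported in $|\theta|\lesssim R$, and $\|u\|_{L^1}\lesssim R^{1/2}\|u\|_{L^2}$. Since $\omega\ge\max(m,1/(4R))$, on any band $j'$ we have $\chi_\cJ\,(\omega/\omega_\cJ)^{\pm1/2}\lesssim\Lambda^Ce^{-c|j-j'|^{\sigma_1}}$. We conclude by Plancherel's identity, \eqref{old0}, \eqref{surplus} and $\sigma_1>\sigma$.
\end{proof}

View $f^R$ as a function of $\tau=s/T$, smoothly cut off to $[\frac12,4]$. Lemmas~\ref{l:lin} and~\ref{l:old} give, also after multiplication by a harmless symbol,
\begin{equation}\label{old}
\sum_j\int\Lambda^ne^{\kappa_T\Lambda^\sigma}\big(\|f^R\|_{B^+}+R^{-1/2}\|f^R\|_S\big)\,d\nu\lesssim(\log T)^C\cE_R .
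\end{equation}

\begin{proposition}\label{p:dec}
On $[T_0,s_*]$, $\|\varphi\|_{\sigma,1,\infty}\lesssim\eps s^{-\frac23+2\delta}$ and $\|Z\|_{\sigma,1,\infty}\lesssim\eps s^{-\frac56+2\delta}$.
\end{proposition}

\begin{proof}
Let $s\in[T,2T]$. We insert \eqref{dec} in \eqref{rep} and bound the $\xi$-integral for fixed $(j,\nu)$, ignoring factors $(\Lambda\log T)^C$.

For the current piece and for $R=T/2$ we use the Cauchy--Schwarz inequality and $\|\omega^{-1/2}\|_{L^2_\xi}^2\lesssim\log T$. This gives $\cE_T$ after summation in $(j,\nu)$.

For $R\le T/4$, Lemma~\ref{l:old} reduces the problem to a bound, uniform in $\theta$ and $\theta'$, for
$$
\int_\cJ e^{im(\pm s\pm2R)}\,\omega^{\pm1/2}\,\mathsf s\,\mathsf b\,\Sigma(s,2R)\,\se_{j,\xi}(\theta)\,\overline{h_{j,\xi}(\theta')}\,d\xi .
$$
The points within $T^{-1/3}$ of $\pi\Z\cup\{\pm\xi_j^*\}$ contribute $T^{-1/3}$ for $Z$ and $T^{-1/6}$ for $\varphi$. Elsewhere, by Lemma~\ref{l:band}(i), the phase $m(\pm s\pm2R)+\xi(\theta-\theta')$ has second derivative at least $T^{2/3}$ in modulus. By Lemmas~\ref{l:band}(ii) and~\ref{l:lin}, the supremum and the variation of the amplitude are at most $1$ for $Z$ and $T^{1/6}$ for $\varphi$. The van der Corput lemma gives again $T^{-1/3}$ and $T^{-1/6}$. We sum using $\sum_{R\le T}R^{1/2}\cE_R\lesssim\eps T^\delta$.

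It remains to pass from bands $j$ to blocks $P_n$. For $|n-j|\le C\log T$ the weights differ by a factor $T^{o(1)}$. The other terms are negligible by \eqref{loc}.
\end{proof}

\subsection{High frequencies}

System \eqref{sys} is quasilinear. We therefore control very high frequencies through the semilinear equation for $w$.

\begin{proposition}\label{p:high}
On $[T_0,s_*]$, $E(s)\lesssim\eps s$. Moreover, for $s\in[T,2T]$,
\begin{equation}\label{tail}
\sum_j\int_{\Lambda\ge T^\alpha}\Lambda\, e^{2\Lambda^\sigma}\|\mathcal F(s)\|_{L^2_\xi}\,d\nu\lesssim\eps^2T^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal N=W'(\uU)+W''(\uU)w-W'(U)$. Then $\phi_{ss}+\phi_s/s-\phi_{\eta\eta}/s^2+H\phi=\mathcal N/a$. Conservation of momentum reads
\begin{gather*}
a\mathcal N=-s^{-1}\p_s(s\,w_xw_s)+s^{-2}\p_\eta(w_xw_\eta)+\p_x\mathcal G,\\
\mathcal G=\tfrac12(w_s^2-s^{-2}w_\eta^2+w_x^2)-W(U)+W(\uU)+W'(\uU)w .
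\end{gather*}
So $(\phi,Q)$ solves \eqref{sys} in place of $(\varphi,Z_0)$, with sources $a^{-2}(-w_xw_s,\ w_xw_\eta/s,\ \mathcal G)$. These sources and $\mathcal N$ are analytic in $(x,\bw)$ and at least quadratic in $\bw$.

We use the energy inequality of the first equation for $(\hat\phi_s,\omega\hat\phi)$, and that of \eqref{sys} for $(\hat\phi,\omega^{-1}\hat Q)$. They bound $\p_sE_{j,\nu}$ by $CE_{j,\nu}/s$ plus the $L^2_\xi$ norms of the transforms of the sources. Set $\mathsf a(s)=\|\bw\|_{\sigma_1,\sigma_1\kappa_1,\infty}$. Since $\|\bw\|_{\sigma_1,\kappa_1,2}\lesssim E$, (N1) and (N2) give
$$
E'\le-\frac cs\sum_j\int\kappa_1\Lambda^{\sigma_1}e^{\kappa_1\Lambda^{\sigma_1}}E_{j,\nu}\,d\nu+C\big(s^{-1}+\mathsf a\big)E .
$$

For $\Lambda\le s^{\alpha_1}$ we have $\kappa_1\Lambda^{\sigma_1}\le c_3\Lambda^\sigma$. By Proposition~\ref{p:dec} and (N3), these frequencies contribute $O(\eps s^{-2/3+3\delta})$ to $\mathsf a$ and $O(\eps s)$ to $E$. For $\Lambda\ge s^{\alpha_1}$ we have $\kappa_1\Lambda^{\sigma_1}\ge c_3s^{\sigma\alpha_1}$. By \eqref{H2} and $\sigma_1<1$, these frequencies contribute negligibly to $\mathsf a$. Therefore $\mathsf a\lesssim\eps s^{-2/3+3\delta}$ and
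$$
sE'\le-c\,s^{\sigma\alpha_1}(E-C\eps s)+Cs^{\frac13+3\delta}E .
$$
Since $\sigma\alpha_1>\frac13+3\delta$, we get $E\lesssim\eps s$.

Next, $\kappa_1^{-2/\sigma_1}\lesssim s^{1/12}$. So (N3), (N2) and the bound on $\mathsf a$ give $\|F_l\|_{\sigma_1,c\kappa_1,2}\lesssim\eps^2$. For $\Lambda\ge T^\alpha$ we have $\kappa_1\Lambda^{\sigma_1}\gtrsim T^{(\alpha-\alpha_1)(\sigma_1-\sigma)}\Lambda^\sigma$, and \eqref{tail} follows.
\end{proof}

\subsection{Closing the estimates}

\begin{proposition}\label{p:close}
If $A$ is large enough, then $\|z^T\|_T\lesssim\eps\,\cE_T$.
\end{proposition}

\begin{proof}
We estimate $\p_\tau z^T=T\,\Sigma(T,s)\mathcal F$ in $B^-$. By \eqref{tail} we may restrict to outputs with $\Lambda\le T^\alpha$.

\emph{Terms of order three and higher.} By \eqref{old}, \eqref{H1}, \eqref{tail} and $\alpha<\beta$,
$$
\|\Lambda^{1/2}Z\|_{\sigma,\kappa_T,2}\lesssim\eps T^{-1/2}(\log T)^C.
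$$
Since $\sigma\kappa_T\le1$, (N2) and Proposition~\ref{p:dec} bound the contribution of these terms by
$$
T^{3/2}\cdot\eps T^{-1/2}(\log T)^C\cdot\eps^2T^{-5/3+4\delta}\lesssim\eps^3T^{-1/2}.
$$

\emph{Quadratic terms.} We insert \eqref{rep} and \eqref{dec}. Consider inputs $(j_1,\nu_1)$ and $(j_2,\nu_2)$, labeled so that $\Lambda_1\le\Lambda_2$, and the output $(j,\nu_1+\nu_2)$. Up to harmless symbols on the inputs and the output, the corresponding term is $\Sigma(T,s)\cB(f_1,f_2)$, with $j_3=j$. By \eqref{coef},
$$
|\cc|\lesssim e^{-c\ell}(\omega_1\omega_2\,\omega)^{1/2}\big|_{s=T}.
$$
We have $\Lambda\le\Lambda_1+\Lambda_2+\ell$ and $\Lambda_2\le\Lambda+\Lambda_1+\ell$. By \eqref{conc},
\begin{equation}\label{wt}
e^{\kappa_T\Lambda^\sigma}e^{-c\ell}\lesssim e^{\kappa_T\Lambda_1^\sigma}e^{\kappa_T\Lambda_2^\sigma}\,e^{-c'(\Lambda_1^\sigma+\ell)} .
\end{equation}
The last factor absorbs the sum over $j$ and all powers of $\Lambda_1$ and $\ell$. Since $0<\beta<\frac12$,
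\begin{gather}
\sum_{R\le T}\min(1,R^{1/2}T^{-1/4})\,\cE_R\lesssim\eps T^{-\beta/2}(\log T)^{-A},\label{sum1}\\
\sum_{R\le T}(R/T)^{1/2}\cE_R\lesssim\eps T^{-\beta}.\label{sum2}
\end{gather}
In these sums the term $R=T$ accounts for the current piece.

\emph{Case 1: $f_2$ is old.} We have $\omega\lesssim\Lambda\min(1,m+1/T)$, and $\Sigma(T,s)^{\pm1}$ acts on $B^\pm$ with norm $\lesssim\Lambda^{1/2}$. So Proposition~\ref{p:bil}(i) applies with a loss polynomial in $\Lambda_2$ and $\ell$, which \eqref{old} and \eqref{wt} absorb. Using \eqref{sum1} for both inputs, we get the bound
$$
\eps^2T^{-\beta}(\log T)^{C-2A}.
$$
We choose $A$ larger than this exponent $C$.

\emph{Case 2: $f_2$ is current.} We show that the contribution is $O(\eps T^{-\delta/4}\cE_T)$. Fix $\epsilon>0$ small compared with $\delta$. If $\Lambda_1+\ell\ge T^{\epsilon/2}$, the last factor in \eqref{wt} beats every power of $T$ and of $\Lambda_2$, and the estimate of Case~1 suffices. So we assume $\Lambda_1+\ell\le T^{\epsilon/2}$. Then $\Lambda_2\le2T^\alpha$.

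Suppose $j_2\ge T^\epsilon$. For the second input and for the output, $\tn^2/(s\omega)\lesssim1$, so $\Sigma$ acts boundedly. Moreover $(\omega_2\,\omega)^{1/2}\lesssim T^\alpha$. Proposition~\ref{p:bil}(ii) and \eqref{sum2} give $\eps T^{\alpha-\beta}(\log T)^C\cE_T$, which suffices.

Suppose $j_2\le T^\epsilon$. Then the powers of $N\log T$ below cost at most $T^{\delta/2}$. Let $r=T^{-1/2-\delta}$, and note that $\tn/s\lesssim T^{\alpha-1}\le r$ for the second input and for the output.

Consider first the region where one of these two has $m\le r$. Its $\omega$ is $O(r)$ and its $\xi$ lies in a set of length $O(r)$. Young's inequality at fixed $\tau$ bounds the term in $L^\infty L^2$ by $T^{1/2}r\,\|f_1\|_{L^\infty L^2}\|f_2\|_{L^\infty L^2}$, up to powers of $N$ and $\Lambda_1$. Summing gives $\eps T^{-\delta/2}\cE_T$.

In the remaining region both have $m\ge r$, so $\omega\lesssim m$ for both. By Lemma~\ref{l:lin}, each of the two factors $\Sigma$ acts with norm $\lesssim(T^{2\alpha-1}/r)^{1/2}$. Proposition~\ref{p:bil}(i) and \eqref{sum1} give
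$$
T^{\delta/2}\,T^{2\alpha-\frac12+\delta}\,\eps T^{-\beta/2}\,\cE_T=\eps\,T^{2\alpha-\frac34+2\delta}\cE_T\le\eps\,T^{-4\delta}\cE_T .\qedhere
$$
\end{proof}

For $T_0$ large and $\eps$ small, Propositions~\ref{p:high} and~\ref{p:close} improve \eqref{H2} and \eqref{H1}. So all the estimates above hold for every $s\ge T_0$. At the point $x=\theta+\varphi$ we have
$$
\psi=-\varphi,\qquad\psi_s=-Z_0,\qquad\psi_\eta/s=-Z_1/J,\qquad\psi_x=-Z_2/J .
$$
Theorem~\ref{th:main} now follows from Proposition~\ref{p:dec}.

\section{Asymptotic behavior}\label{s:beh}

\subsection{Scattering}

Let $f_\infty=\sum_Rf^R$. By Lemma~\ref{l:lin} and Proposition~\ref{p:close} the series converges. Through \eqref{rep} it defines a solution $\varphi_\infty$ of \eqref{lin}. For $s\in[T,2T]$,
$$
f-f_\infty=\Sigma(s,T)z^T-\sum_{R\ge T}f^R .
$$
The Cauchy--Schwarz inequality in $\xi$ gives
$$
|\varphi-\varphi_\infty|\lesssim T^{-1/2}\sum_{R\ge T}\eps^2R^{-\beta}(\log R)^2\lesssim\eps^2s^{-1+2\delta}.
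$$
Moreover $\psi(x)=-\varphi(x+\psi)=-\varphi(x)+O(\eps^2s^{-3/2+4\delta})$. This proves the first estimate of Theorem~\ref{th:scat}, with $\psi_\infty=-\varphi_\infty$.

\subsection{Modulation equation}

Choose $h_{0,\xi}$ smooth in $\xi\in[-1,1]$, with $h_{0,0}=h_*$ a positive constant. Set
$$
\psi_{\rm av}=-\operatorname{Re}\int_\R\int_{-1}^1\hat\varphi_\infty(0,\xi,\nu)\,h_*\,e^{i\xi x+i\nu\eta}\,d\xi\,d\nu .
$$
This function solves \eqref{av}. We estimate $\psi_\infty-\psi_{\rm av}$ as in Proposition~\ref{p:dec}. The pieces with $R\ge T/2$ contribute $O(\eps s^{-1+2\delta})$, as above. For $R\le T/4$, the singular factor $\omega^{-1/2}$ now comes multiplied by $e^{-i\xi x}h_{0,\xi}(x)-h_*=O(\xi)$. The amplitudes then obey the same bounds as those of $Z$, and these pieces contribute $O(\eps s^{-5/6+2\delta})$. This completes the proof of Theorem~\ref{th:scat}.

\appendix

\section{Genericity of dispersive spectral stability}\label{s:gen}

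Let $\mathsf f=\log a$. The operator $H$ is conjugate to $-\p^2+V$ with $V=\mathsf f''+\mathsf f'^2$. A variation $\dot{\mathsf f}$ induces $\dot V=a^{-2}(a^2\dot{\mathsf f}')'$. So a smooth periodic function $P$ satisfies $\int_0^1P\dot V=0$ for all $\dot{\mathsf f}\in\mathcal A$ if and only if $P$ is a multiple of $a^2$.

Suppose a gap is closed, and let $y_1,y_2$ be real orthonormal eigenfunctions there. The product $y_1y_2$ has zeros, so it is not a multiple of $a^2$, and some variation opens the gap at first order. Hence the set $\mathcal O$ of those $\mathsf f$ for which all gaps are open is a dense $G_\delta$.

\begin{lemma}\label{l:ind}
Let $\mathsf f\in\mathcal O$, and take finitely many points $(j_i,\xi_i)$ with distinct positive values $m_{j_i}(\xi_i)$. Consider the quantities $\p_\xi^lm_{j_i}(\xi_i)$, with $l\le2$ if $\xi_i\notin\pi\Z$ and $l=0$ otherwise. Their differentials with respect to $\mathsf f$ are linearly independent modulo the differential of $c_0$.
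\end{lemma}

\begin{proof}
We use products of solutions, as in \cite{PT}. Let $E=m_j(\xi)^2$ and $P=a^2|h_{j,\xi}|^2$, so that $\dot E=\int_0^1P\dot V$. Recall that $2c_0^2=\p_\xi^2(m_0^2)(0)$. A linear relation between the differentials thus gives a linear relation between the functions $\p_\xi^lP$ at the points $(j_i,\xi_i)$ and at $(0,0)$.

Choose $x_0$ at which no band-edge eigenfunction vanishes. Then $P(x_0)>0$ for all $(j,\xi)$. Let $y_n$ be the Dirichlet eigenfunctions of $-\p^2+V$ on $[x_0,x_0+1]$, with eigenvalues $E_n^D$. No $y_n$ is periodic or antiperiodic, so $[y_n'^2]:=y_n'(x_0+1)^2-y_n'(x_0)^2\ne0$. The functions $P$ and $y_n^2$ solve $-u'''+4Vu'+2V'u=4\mathsf Eu'$, with $\mathsf E=E$ and $\mathsf E=E_n^D$ respectively. Integration by parts gives
$$
\int_{x_0}^{x_0+1}P\,(y_n^2)'=\frac{[y_n'^2]}2\,\frac{P(x_0)}{E-E_n^D}.
$$
So the corresponding combination of the rational functions $z\mapsto\p_\xi^l\big(P(x_0)/(E-z)\big)$ has infinitely many zeros, and vanishes identically. Since $\p_\xi E\ne0$ for $\xi\notin\pi\Z$, the term $(i,l)$ has a pole of order exactly $l+1$ at $m_{j_i}(\xi_i)^2$. Hence its coefficient is zero.
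\end{proof}

We use the following consequence of the Sard--Smale theorem \cite{Sm}. Let $\Psi(\mathsf f,\xi)=0$ be a system of $n+1$ smooth equations, with $\xi$ in an $n$-dimensional manifold. Then the set of $\mathsf f$ for which there is a solution with $\p_{\mathsf f}\Psi$ onto is meagre. Indeed, these solutions form a separable manifold whose projection to $\mathcal A$ is Fredholm of index $-1$. By Lemma~\ref{l:ind}, every failure of (A) with $\mathsf f\in\mathcal O$ falls under one of countably many such systems, as we now check.

A failure of (A1) is one equation, with $n=0$. A failure of (A2) gives the two equations $m_j'=c_0$ and $m_j''=0$, with $n=1$.

For (A3), label the resonance so that $|\lambda_1|+|\lambda_2|=|\lambda_3|$. The three frequencies are distinct unless $j_1=j_2$ and $\xi_1=\pm\xi_2$. Stratify $\Gamma$ by the lines $\xi_i\in\pi\Z$ and, when $j_1=j_2$, the line $\xi_1=\xi_2$.
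\begin{itemize}
\item On the open stratum, a failure gives three independent equations: $\Omega=0$ together with either $v_1=v_2=v_3$, or $v_p=v_q$ and $\lambda_p''+\lambda_q''=0$.
\item On a line $\xi_i\in\pi\Z$, away from intersection points, only $v_i$ vanishes. So a failure requires $\Omega=0$ and $v_p=v_q$. These equations are independent, except when $j_1=j_2$ and $\xi_1=-\xi_2$. In that case $v_1=-v_2\ne0$ and there is no failure.
\item On the line $\xi_1=\xi_2$, a failure requires $\Omega=0$ and either $v_1=v_3$ or $\lambda_1''=0$. These are again two independent equations.
\item At the finitely many intersection points, the equation $\Omega=0$ suffices.
\end{itemize}
This proves Theorem~\ref{th:gen}.

\section{Proofs of bilinear estimates}\label{s:bil}

We prove Proposition~\ref{p:bil}, starting with (i). We write $\lessapprox$ for inequalities up to $(N\log T)^C$.

\emph{Reduction.} We have $\|\cB\|_{L^2}\lesssim T^{1/2}\|f_1\|_{B^+}\|f_2\|_{B^+}$, which disposes of output frequencies $L\ge T^2$. We treat each of the other $O(\log T)$ dyadic blocks by duality. An input measured in $B^+$ is split dyadically in $\zeta$. An input measured in $S$ is split into unit intervals centered at integers $l$, with weights $\langle l\rangle^{-2}$. The shift by $l$ is transferred to the test function, at the cost $\langle l\rangle^{1/2}$. It remains to prove
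$$
I:=T^{1/2}\int_\Gamma\int_{\zeta_1+\zeta_2+\zeta_3=-T\Omega}|\cc|\prod_{i=1}^3G_i(\zeta_i,\xi_i)\ \lessapprox\ T^{-n/4},\qquad n\in\{0,1,2\}.
$$
Here $G_i\ge0$ is supported in $|\zeta|\le L_i$, with $L_i\ge1$ and $\|G_i\|_{L^2}\lesssim L_i^{-1/2}$. For $i\le n$, $G_i=\mathbf 1_{|\zeta|\le1}$ and $L_i=1$.

If some $\xi_i$ is restricted to a set of length $r$, Young's inequality at fixed $\tau$ gives
\begin{equation}\label{thin}
I\lesssim(Tr)^{1/2}\sup|\cc| .
\end{equation}
So the region $\min|\lambda_i|\le1/T$ contributes $O(T^{-1/2})$. Outside it, $|\cc|^2\lesssim\rr$.

\emph{Outside $\mathcal R$.} Choose $i>n$ with $L_i$ maximal. Then $\vk T\rr\le T|\Omega|\le3L_i$, so $T^{1/2}|\cc|\lessapprox L_i^{1/2}$. Let $\Phi_p$ be the function on $\R\times\Z$ with Fourier transform $G_p(\zeta-T\lambda_p(\xi),\xi)$. The Cauchy--Schwarz inequality and Plancherel's identity give $I\lessapprox\|\Phi_p\|_{L^4}\|\Phi_q\|_{L^4}$.

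Always $\|\Phi_p\|_{L^4}\lesssim1$, by Bernstein's inequality. We claim that $\|\Phi_p\|_{L^4}\lessapprox T^{-1/4}$ for $p\le n$. By Lemma~\ref{l:band}(i), $\T$ is a union of $O(\log T)$ short intervals $J$ such that either $|J|\le T^{-1/3}$ or $|\lambda_p''|\gtrsim N^{-4}|J|$ on $J$. The fourth power of the norm of the part of $\Phi_p$ coming from $J$ is bounded by the measure of the set of $(\xi,h,h')$ such that
$$
|\lambda_p(\xi+h+h')-\lambda_p(\xi+h)-\lambda_p(\xi+h')+\lambda_p(\xi)|\le4/T,
$$
with all four points in $J$. In the first case this measure is $O(1/T)$. In the second, $|hh'|\lesssim N^4/(T|J|)$, so it is $O(N^4T^{-1}\log T)$. This proves the claim.

\emph{On a cell.} By Proposition~\ref{p:geo}(b), on any $i$-slice and for any $E$,
\begin{equation}\label{slice}
\int|D_i\Omega|\,\mathbf 1_{|T\Omega-E|\le L}\lesssim L/T .
\end{equation}

Let $n=0$ and $i=i_0$. For fixed $(\zeta_i,\xi_i)$, property (a) and \eqref{slice} show that the integral of $\rr$ over the admissible $(\zeta_p,\xi_p)$ is $\lessapprox L_pL_q/T$. The Cauchy--Schwarz inequality gives $I\lessapprox(L_pL_q)^{1/2}\prod_l\|G_l\|_{L^2}\lesssim1$.

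Let $n=1$. Since $\sum_iD_i\Omega=0$, property (a) lets us split the cell into two parts. On each part, after possibly exchanging $2$ and $3$, we have $|D_2\Omega|\ge\vk\rr/2$ and $3\ne i_0$. Let $\mathcal K$ be the indicator function of the domain of integration. Then
$$
I\lesssim T^{1/2}\Big(\int\rr\,\mathcal K\,G_2^2\Big)^{1/2}\Big(\int\mathcal K\,G_3^2\Big)^{1/2}.
$$
We integrate over $2$-slices in the first factor, using \eqref{slice}, and over $3$-slices in the second, using (b). This gives
$$
I\lessapprox T^{1/2}\Big(\frac{L_3}{TL_2}\Big)^{1/2}\Big(\frac{L_2}{T^{1/2}L_3}\Big)^{1/2}=T^{-1/4}.
$$

Let $n=2$. Split the cell into the sets $u/2<|D_3\Omega|\le u$, with $u$ dyadic and $1/T<u\lesssim1$, and the set $|D_3\Omega|\le u=1/T$. Let $\mathcal K$ be the indicator function of one of these sets intersected with $\{|T\Omega+\zeta_3|\le2,\ |\zeta_3|\le L_3\}$. Its $3$-slices have length $\lesssim1/(uT)$ by \eqref{slice}. By (c), $\int\rr\,\mathcal K\,d\xi\,d\zeta_3\lessapprox uL_3/T$. So each set contributes
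$$
\lesssim T^{1/2}\Big(\int\mathcal K\,G_3^2\Big)^{1/2}\Big(\int\rr\,\mathcal K\Big)^{1/2}\lessapprox T^{1/2}\Big(\frac1{uTL_3}\Big)^{1/2}\Big(\frac{uL_3}T\Big)^{1/2}=T^{-1/2}.
$$
This proves (i).

\emph{Proof of} (ii). We make the same reduction, with $n\in\{0,1\}$. By \eqref{thin} we may discard the points where $\xi_2$ or $\xi_3$ is within $T^{-2}$ of $\pi\Z$. Elsewhere (S2), \eqref{k2} and \eqref{k3} give $|v_2|,|v_3|\ge1-CT^{-2\epsilon}$, while $|v_1|\le1-c(2+j_1)^{-2}$ by \eqref{k1}. So $|D_2\Omega|,|D_3\Omega|\gtrsim(2+j_1)^{-2}$, and $\Omega$ has $O(1)$ monotonicity intervals on $2$-slices and $3$-slices. We repeat the arguments for $n=0$ and $n=1$ with $\rr$ replaced by $1$, now using \eqref{slice} on both families of slices. They give $I\lesssim(2+j_1)^CT^{-n/2}$. \qed

\end{document}
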